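\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\scX}{\mathscr{X}}
\newcommand{\gD}{\mathfrak{D}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
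\newcommand{\tH}{\bar H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\EK}{\mathrm{EK}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title[A $p$-adic Shintani lift]
{A $p$-adic Shintani lift to metaplectic completed cohomology}
\author{Claude}
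\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field containing an imaginary quadratic field in which the odd prime $p$ does not split. It is shown that cusp forms of parallel even weight on $\PGL_2/F$ which satisfy Waldspurger's sign condition lift to $p$-adic metaplectic forms on $\SL_2/F$, although their classical lifts are not of cohomological type. When $F$ is imaginary quadratic the lift extends to $p$-adic families, whether or not classical points are dense in them. The kernel of the lift is a realisation of the Weil representation in the completed cohomology of $\Sp_{2g}$, constructed from a supersingular abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Metaplectic forms over totally complex fields}

Let $F$ be a totally complex number field of degree $2r$, and put $\bG=\SL_2/F$ and $\bH=\PGL_2/F$. We fix an odd prime $p$ and an isomorphism $\C\cong\C_p$. The metaplectic double cover of $\bG$ splits at the infinite places, so each sufficiently small congruence subgroup $\Gamma=\bG(F)\cap K^pK_p$ carries a Kubota symbol $\kappa:\Gamma\to\{\pm1\}$. Hill and Loeffler \cite{HL}, following Emerton \cite{Em}, take as their $p$-adic metaplectic forms the genuine completed cohomology spaces
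\[
 \tH^s_\varepsilon(\hat K^p)=H^s(\Gamma,\cC(K_p)\otimes\kappa),
\]
where $\cC$ denotes continuous $\C_p$-valued functions (see \cite[\S\S2.3, 4.3]{HL}; we complete at all primes above $p$ at once). For almost all primes $\gq$ these spaces carry a Hecke operator $\tilde T_\gq$, normalised in section \ref{weil} below.

\begin{definition}
The \emph{big Hecke algebra} of tame level $K^p$ is the closure of the algebra generated by the $\tilde T_\gq$, for $\gq$ outside a finite set, in the product over $n$ and $K_p$ of the endomorphism rings of $H^r(\Gamma,\Z_p[\sqrt{-1}]/p^n\otimes\kappa)$. A system of eigenvalues is \emph{$p$-adically automorphic} if it defines a continuous $\C_p$-valued character of such an algebra.
\end{definition}

It is natural to ask whether these spaces obey a Shimura correspondence. The classical correspondence \cite{Fl,Wa80,Wa91} says rather little about this. At a complex place it doubles the infinitesimal character, so metaplectic forms of cohomological type correspond only to forms of odd weight on $\bH$. Forms of even weight, and in particular all those attached to elliptic curves, correspond to metaplectic forms which are not cohomological. One cannot expect to reach them by $p$-adic approximation either, since classical points are believed to be sparse in families over $F$ \cite{CM}. We shall show that these forms nevertheless have $p$-adic lifts.

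\subsection{The lift of a cusp form}

Let $\chi_\cyc$ be the $p$-adic id\`ele class character of $F$ with $\chi_\cyc(\gq)=N\gq$. For a cuspidal representation $\pi$ of $\bH$ we write $a_\gq$ for the eigenvalue of the usual double coset operator $T_\gq$. We say that $\pi$ satisfies the \emph{sign condition} if some quadratic twist of $\pi$ has root number $+1$. This is the condition for a classical lift to exist \cite{Wa91}; it holds, for example, if some local component of $\pi$ is special.

\begin{theorem}\label{thmA}
Suppose that $F$ contains an imaginary quadratic field $k$ in which $p$ does not split. Then $\chi_\cyc$ has a continuous square root; let $\xi$ be any such. Let $\pi$ be a cuspidal representation of $\bH$ of parallel even weight $2\ell+2\ge2$ which satisfies the sign condition. Then the system of eigenvalues
\[
 \tilde T_\gq\longmapsto \xi(\gq)\,a_\gq
\]
is $p$-adically automorphic. If $F=k$, it is the system of eigenvalues of a non-zero vector in $\tH^1_\varepsilon(\hat K^p)$ for some $K^p$.
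\end{theorem}

There is no hypothesis on $\pi$ at $p$, and $F$ need not be a CM field; Galois representations play no part in the proof. Evaluating at the local elements $-1$, we see that $\xi$ can exist only if all local degrees of $F$ at $p$ are even. Thus for imaginary quadratic fields the theorem covers every odd prime for which its statement makes sense.

An open maximal ideal of the big Hecke algebra lies in the support of one of the finite groups which define it. By d\'evissage we obtain the following.

\begin{corollary}
With the same hypotheses, the reduction of the system $\xi(\gq)a_\gq$ occurs in $H^r(\Gamma,\Fb\otimes\kappa)$ for some congruence subgroup $\Gamma$ of $\SL_2(F)$.
\end{corollary}

\subsection{Families}

Now let $F=k$, and let $\gp$ be the prime above $p$. By a \emph{family through $\pi$} we shall mean an overconvergent eigenclass over an irreducible affinoid $Z$, with eigenvalues $\mathbf a_\gq\in\cO(Z)$, which specialises to $\pi$ at one point (Definition \ref{family}). The components of the Bianchi eigenvariety through a small slope refinement of $\pi$ give such families (Remark \ref{components}).

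\begin{theorem}\label{thmB}
Let $F=k$, and let $\pi$ and $\xi$ be as in Theorem \ref{thmA}, with $\pi$ unramified at $\gp$. For any family through $\pi$, the assignment $\tilde T_\gq\mapsto\xi(\gq)\mathbf a_\gq$ defines a continuous homomorphism from a big Hecke algebra to $\cO(Z)$. For every $z$ in a Zariski open neighbourhood of the point $\pi$, the system $\xi(\gq)\mathbf a_\gq(z)$ has an eigenvector in $\tH^1_\varepsilon(\hat K^p)$.
\end{theorem}

We emphasise that $\pi$ is allowed to be the only classical point of $Z$.

\subsection{The theta class}

Both theorems come from a $p$-adic substitute for the theta function.

\begin{theorem}\label{thmC}
Let $k$ be an imaginary quadratic field in which $p$ does not split, and let $\A^p$ be its ring of finite ad\`eles away from $p$. There is an id\`ele $\eta\in\A^{p\times}$ such that, for every $g\ge1$, the Weil representation $\omega_\eta$ of $\widetilde{\Sp}_{2g}(\A^p)$ has a non-zero equivariant map to the completed cohomology $\varinjlim_{K^p}\tH^g_\varepsilon(\hat K^p)$ of $\Sp_{2g}/k$.
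\end{theorem}

The case $g=2$ shows that the vanishing of $\tH^0_\varepsilon$ and $\tH^1_\varepsilon$ for groups with finite congruence kernel, proved in \cite[\S4.3]{HL}, does not continue to degree $2$.

The idea is as follows. Let $E$ be an elliptic curve with complex multiplication by $k$. The group $\GL_g(k)$ acts by quasi-isogenies on $E^g\times E^g$, preserving the Poincar\'e bundle. Modulo $p$ the curve is supersingular, and this action extends to $\Sp_{2g}(k)$. On the tower of prime-to-$p$ covers, the cohomology of the bundle is the Weil representation, placed in degree $g$. Restriction to the origin therefore gives a class of degree $g$ in group cohomology. This class is integral and Hecke equivariant, so it defines theta lifts even of torsion classes.

The main difficulty is to show that a lift is non-zero, since there is no $q$-expansion. We extend the class over the universal deformation ring, and calculate a kind of modular symbol of it at the point given by $E$. The result is a convergent Dirichlet series whose coefficients are toric periods of $\pi$.

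\subsection{Relation to earlier work}

Over $\Q$, Shintani's lift \cite{Sh} was interpolated by Stevens \cite{St}, and subsequently by Park \cite{Pa} and Longo--Nicole \cite{LN}; the opposite direction is treated by Hida \cite{Hi95} and Ramsey \cite{Ra}. These works use $q$-expansions and dense sets of classical holomorphic forms. At a complex place an interpolated series of cycle integrals does not by itself define a cohomology class, so a different method is needed.

The construction of the Weil representation from line bundles on abelian varieties is Mumford's \cite{Mu}. The idea of treating the higher coherent cohomology of an indefinite line bundle as a theta cocycle is due to Kallal and Venkatesh \cite{KV,Ka}, who use it for Kudla--Millson theory. The use of supersingular points to change the group goes back to Serre \cite{Se}. Our modular symbol turns out to be a form of the Eisenstein--Kronecker class of Kings and Sprang \cite{KS}, which builds on \cite{BK}; see \cite{RS} for the version over the dual abelian variety, and \cite{Sc,BCG} for related explicit cocycles. Fourier theory \cite{ST} has been used to interpolate such classes at non-ordinary primes in \cite{KS2}. What we add is the symplectic symmetry of these classes over $k$ at supersingular primes, and the resulting lift and its non-vanishing.

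We do not prove a converse to Theorem \ref{thmA}, nor non-vanishing on families with no classical point of even weight. We also do not show that the lifted eigenvectors have finite slope, which would be needed to place them on the eigenvariety of \cite{HL}.

\section{Background on theta lifts and periods}

In this section we shall fix notation and recall some standard results. Let $k\subset\C$ be an imaginary quadratic field with a single prime $\gp$ above $p$, let $\cO$ be the localisation of $\cO_k$ at $\gp$, and let $\cO_\gp$ be its completion. Let $F$ be an extension of $k$ of degree $r$. We choose a complete discrete valuation ring $W\subset\cO_{\C_p}$ with residue field $\Fb$, over which $E=\C/\cO_k$ has a smooth model together with its endomorphisms.

\subsection{The Weil representation}\label{weil}

The metaplectic cover of $\Sp_{2g}/k$ splits over $\Sp_{2g}(k)$, $\Sp_{2g}(\C)$ and $\Sp_{2g}(\cO_\gp)$. Dividing the first splitting by the other two, we lift $\Sp_{2g}(\cO)$ to $\widetilde{\Sp}_{2g}(\A^p)$. With this lift, a congruence subgroup acts on the $\hat K^p$-fixed vectors of a genuine representation by its Kubota symbol.

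Fix a non-trivial character $\psi$ of $\A_k/k$. Let $\T=\T_1\oplus\T_2$ be the standard symplectic module $(\A^p)^g\oplus(\A^p)^g$. For an id\`ele $\eta$ we write $\omega_\eta$ for the Weil representation attached to $x\mapsto\psi(\eta x)$, in the Schr\"odinger model on $\T_1$ (see \cite{We,MVW}). Its defining formulae involve only roots of unity of order prime to $p$ and square roots of rational $p$-adic units. It therefore preserves the module $\cS$ of $W$-valued Schwartz functions on $\T_1$.

The subgroup $\SL_g$ of the Siegel Levi acts on $\cS$ linearly. Let $\bN_i$ be the unipotent subgroup which fixes $\T_i$ pointwise; then $\bN_2$ acts by multiplication by characters of the second degree. The functionals
\[
 \ev_1(\varphi)=\int\varphi,\qquad \ev_2(\varphi)=\varphi(0)
\]
are invariant under $\bN_1$ and $\bN_2$ respectively, and $\ev_i$ identifies the coinvariants of $\cS$ under the subgroup $\T_i$ of the Heisenberg group with $W$.

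When $g=1$ we write $[t]$ for a lift of the diagonal element which acts on $\T_1$ by $t^{-1}$. Then
\begin{equation}\label{torus}
 \omega_\eta([t])\varphi(x)=\chi_\psi([t])\,(\eta,t)\,|t|^{1/2}\varphi(tx).
\end{equation}
Here $(\ ,\ )$ is the quadratic Hilbert symbol, and $\chi_\psi$ is a genuine character of the ad\`elic torus, with values in $\mu_4$, which is trivial on rational points. We use the same notation over $F$, with $\psi\circ\tr_{F/k}$ in place of $\psi$, and define
\[
 \tilde T_\gq=\chi_\psi([\varpi_\gq])^{-1}\,\hat K_\gq[\varpi_\gq]\hat K_\gq .
\]

Let $V$ be the space of trace zero $2\times2$ matrices over $F$, with $\langle u,v\rangle=\frac12\tr(uv)$ and $Q(v)=\langle v,v\rangle$, so that $\bH=\mathrm{SO}(V)$. We identify $V$ with $k^g$, where $g=3r$, using an $\cO$-basis of the $p$-integral matrices. For $d\in F^\times$, the form $\tr_{F/k}(d\langle\ ,\ \rangle)$ identifies $V$ with its dual, and so embeds the restriction of scalars of $\bH\times\bG$ in $\Sp_{2g}$. For any given $\varphi\in\cS$, the Eichler commutation relation \cite{Wa80,Ral} states that for almost all $\gq$
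\begin{equation}\label{eichler}
 \tilde T_\gq\varphi=(d\eta,\varpi_\gq)_\gq\sqrt{N\gq}\;T_\gq\varphi .
\end{equation}

\subsection{Toric periods}

Let $\sigma$ run through the $r$ embeddings $F\to\C$ over $k$. We write $\cV$ for the space of functions of a tuple $e=(e_\sigma)$ of isotropic vectors $e_\sigma\in V_\sigma$ which are polynomial of bidegree $(\ell,\ell)$ in each $(e_\sigma,\bar e_\sigma)$. Let $X$ be the symmetric space of $\bH$, and let $Y=\bigsqcup_h\Gamma_h\backslash X$ be the arithmetic quotient of a neat level $K$. By weak approximation we may take the representatives $h$ to be trivial at $p$. If $\pi$ has weight $2\ell+2$, then $\pi_f^K$ is its Hecke eigenspace in $H^r_c(Y,\cV^*)$ \cite{Ha}. Each $\alpha\in\pi_f^K$ is represented by a rapidly decreasing closed form, and its pairing with a closed form of moderate growth is given by integration \cite{Bo}.

Suppose that $t=Q(v)$ is not a square. Then $v$ determines a product of geodesics in $X$, with compact quotient $C_v$ by its stabiliser in $\Gamma_h$. A choice of square roots $c_\sigma$ of $\sigma(t)$ orients $C_v$. The quantities
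\begin{align*}
 \per_h(\alpha,v)&=\prod_\sigma c_\sigma^{-1}\int_{C_v}\Big\langle\alpha,\prod_\sigma|\langle v_\sigma,e_\sigma\rangle|^{2\ell}\Big\rangle,\\
 b_t(\alpha,\Phi)&=\vol(K)\sum_h\ \sum_{v\in\Gamma_h\backslash V,\ Q(v)=t}\Phi(h^{-1}v)\per_h(\alpha,v)
\end{align*}
do not depend on this choice. Here $\Phi$ is a $K$-invariant Schwartz function on the finite ad\`elic points of $V$. Note that $b_t$ is independent of $K$, and depends only on the restriction of $\Phi$ to the quadric $Q=t$. We write $1_p$ for the characteristic function of the integral matrices in $V\otimes\Q_p$.

We shall use the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}: if a quadratic twist $\pi\otimes\chi_0$ has root number $+1$, then $L(\frac12,\pi\otimes\chi)\ne0$ for infinitely many quadratic $\chi$ which agree with $\chi_0$ at a prescribed finite set of places. Since $F$ is totally complex, the root number of $\pi\otimes\chi$ depends only on the components of $\chi$ at the primes where $\pi$ ramifies.

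\begin{lemma}\label{periods}
Suppose that $L(\frac12,\pi)\ne0$ and $0\ne\alpha\in\pi_f$. Then there are a non-square $t$ and a function $\Phi=\varphi\otimes\Phi_p$, with $\varphi\in\cS$, such that $b_t(\alpha,\Phi)\ne0$. If $F=k$ and $\alpha$ is fixed by $\bH(\cO_\gp)$, we may take $\Phi_p=1_p$ and $t$ a non-square unit at $\gp$.
\end{lemma}

\begin{proof}
Choose a non-square $t$ which is a square at each prime where $\pi$ ramifies, and such that $L(\frac12,\pi\otimes(t,\cdot))\ne0$. In the second case we also take $t$ to be a non-square unit at $\gp$. Let $T$ be the stabiliser of a vector $v$ with $Q(v)=t$. At every place either $T$ is split or $\pi$ is a principal series, so every local component of $\pi$ has a $T$-invariant functional. By Waldspurger's theorem \cite{Wa85}, the $T$-period is then non-zero on $\pi$, and it factors into local functionals.

At a complex place the invariant functional is unique up to a scalar. It does not vanish on the cohomological vector, paired with the $T$-invariant vector of $\cV$, by \cite[\S8]{Hi94} or \cite{Su}. Hence integration over the cycle attached to $T$ is a non-zero functional $\wp$ on $\pi_f$. By Witt's theorem, $b_t(\alpha,\Phi)$ is a non-zero multiple of
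\[
 \int_{T(\A_{F,f})\backslash\bH(\A_{F,f})}\Phi(h^{-1}v)\,\wp(h\alpha)\,dh .
\]
Choose $h$ with $\wp(h\alpha)\neq0$, and let $\Phi$ restrict to the characteristic function of $Kh^{-1}v$ on the quadric. In the second case the spherical vector is a test vector at $\gp$ \cite{GP}, so we may take $h_\gp=1$. Moreover $\bH(\cO_\gp)$ is transitive on the integral vectors with $Q=t$, so we may take $\Phi_p=1_p$.
\end{proof}

\section{The theta class}

In this section $g$ is any positive integer.

\subsection{A symplectic action in characteristic $p$}

Let $E_0$ be the special fibre of $E$. It is supersingular, so it has a non-zero endomorphism $j$ with $ja=\bar aj$ for $a\in\cO_k$. The dual of $j$ is $-j$. We identify $E$ with its dual, and let $\cP$ be the Poincar\'e bundle on $A=E^g\times E^g$. Put
\[
 \scG=\left\{\smat abcd\in\Sp_{2g}(\cO): c\equiv0\bmod\deg j\right\}.
\]
With $D=\smat100j$, we let $\gamma\in\scG$ act on the special fibre $A_0$ by the prime-to-$p$ quasi-isogeny
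\[
 D^{-1}\gamma D=\begin{pmatrix}a&bj\\ j^{-1}c&\bar d\end{pmatrix}.
\]
This preserves the symmetric homomorphism $\phi:A_0\to A_0^\vee$ attached to $\cP$. Indeed, write $\mathbf w=\smat01{-1}0$. Up to sign, $\phi$ is the quaternion Hermitian matrix $\smat0110=D^*(j^{-1}\mathbf w)D$, and
\[
 \gamma^*(j^{-1}\mathbf w)\gamma=j^{-1}\,{}^t\gamma\mathbf w\gamma=j^{-1}\mathbf w .
\]

Let $R$ be the universal deformation ring of $(A_0,\phi)$ over $W$, with maximal ideal $\mathfrak m$. Let $A_n$ be the universal abelian scheme over $R_n=R/\mathfrak m^n$. The symmetric rigidified line bundles with a given $\phi$ form a torsor under an \'etale group of exponent $2$, so $\cP$ lifts uniquely to such a bundle on $A_n$. Let $\tilde A_n$ be the inverse limit of the covers $[N]:A_n\to A_n$ with $p\nmid N$. The pullback of $\cP$ to $\tilde A_n$ is determined by $\phi$ up to a unique rigidified isomorphism. Prime-to-$p$ quasi-isogenies transport deformations, and so $\scG$ acts compatibly on $R$, on $\tilde A_n$, and on this pullback.

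The abelian scheme $A$ defines a point $R\to W$, which is fixed by $\GL_g(\cO)$. We shall call it the \emph{CM point}.

\begin{lemma}\label{congruence}
Every action of $\scG$ on a $W$-module of finite length is trivial on a principal congruence subgroup of $\gp$-power level.
\end{lemma}

\begin{proof}
Every automorphism of such a module has finite order. Hence for each root $\alpha$, the $x\in\cO$ for which the root element $u_\alpha(x)$ lies in the kernel form a non-zero additive group. This group is stable under squares of units. Since $4y=(y+1)^2-(y-1)^2$, it is stable under multiplication by $\gp$, and so it contains $\gp^s$ for some $s\geq1$. For $x,y\in\gp^s$ the element $\alpha^\vee(1+xy)$ is a product of elements of $u_{\pm\alpha}(\gp^s)$. By the Gauss decomposition over the local ring $\cO$, the kernel contains the congruence subgroup of level $\gp^{2s}$.
\end{proof}

\subsection{Definition of the class}

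We identify the prime-to-$p$ rational Tate module of $E$ with $\A^p$, and that of $A_0$ with $\T$ by means of $D$. Then $\scG$ acts on $\T$ in the standard way. The commutator pairing $e$ of $\cP$ is trivial on each $\T_i$, and pairs $\T_1$ with $\T_2$ by the Weil pairing. The latter satisfies $e_E(ax,j^{-1}y)=e_E(x,j^{-1}ay)$ for $a\in k$. Therefore $e(x,y)=\psi(\eta\,{}^tx\mathbf wy)$ for an id\`ele $\eta$ which does not depend on $g$. From now on $\cS$ carries the representation $\omega_\eta$ for this $\eta$.

Recall Mumford's construction \cite[\S4]{Mu}. Translation by $x\in\T$ lifts to an automorphism of $\cP$ on $\tilde A_n$. There is a distinguished lift $\tau(x)=y\iota y^{-1}\iota$, where $y$ is any lift of $x/2$ and $\iota$ is the normalised lift of $-1$. These lifts satisfy
\[
 \tau(x)\tau(x')=e(x/2,x')\tau(x+x'),\qquad\gamma\tau(x)\gamma^{-1}=\tau(\gamma x).
\]
Each $[N]^*\cP$ is non-degenerate of index $g$. Hence $H^s(\tilde A_n,\cP)$ vanishes for $s\ne g$, and is a smooth representation of the Heisenberg group for $s=g$. Let $\delta_n$ be the module of Heisenberg homomorphisms $\cS\to H^g(\tilde A_n,\cP)$.

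By the lattice model, $\cS$ is compactly induced from the integral Tate module, which is a self-dual lattice of pro-order prime to $p$. By Frobenius reciprocity and descent, $\delta_n\cong H^g(A_n,\cP)$ is free of rank one over $R_n$. The geometric action of $\scG$ and the action $\omega_\eta$ induce the same automorphisms of the Heisenberg group, so $\scG$ acts on $\delta_n$. Thus $\cL_n=\delta_n^{-1}\otimes\cP$ is a $\scG$-equivariant line bundle on $\tilde A_n$, and evaluation gives a $\scG$-equivariant map
\begin{equation}\label{intoH}
 \cS\longrightarrow H^g(\tilde A_n,\cL_n).
\end{equation}

Let $J_n$ be the stalk of $\cL_n$ at the origin, modulo the $n$-th power of the maximal ideal, and let $J=\varprojlim J_n$. Each $J_n$ has finite length. By Lemma \ref{congruence}, the action on $J$ extends continuously to the closure $\bar\scG$, which is open in $\Sp_{2g}(\cO_\gp)$.

\begin{definition}
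The \emph{theta class} $\theta_n\in\Ext^g_{W[\scG]}(\cS,J_n)$ is the composite
\[
 \cS[-g]\longrightarrow H^g(\tilde A_n,\cL_n)[-g]\cong R\Gamma(\tilde A_n,\cL_n)\longrightarrow J_n
\]
in the derived category of $W[\scG]$-modules.
\end{definition}

These classes are compatible as $n$ varies. An arithmetic group has a resolution by finitely generated free modules, so its cohomology commutes with inverse limits of modules of finite length. Hence for an arithmetic group $\Pi\subset\scG$ and a $\Pi$-stable submodule $M\subset\cS$ of finite rank, we obtain a class
\[
 \theta_M\in H^g(\Pi,\Hom(M,J)).
\]

\begin{proposition}\label{hecke}
Let $\bL$ be $\Sp_{2g}$ or $\bH\times\bG$, and let $Y_\bL$ be its arithmetic quotient of sufficiently small level $K^pK_p$, with $K_p\subset\bar\scG$. The theta class defines maps
\[
 \theta:\cS^{\hat K^p}\longrightarrow H^g(Y_\bL,J\otimes\kappa),
\]
which commute with changes of tame level and with all Hecke operators away from $p$.
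\end{proposition}

\begin{proof}
Let $I$ be the genuine representation of $\tilde\bL(\A^p)$ compactly induced from the trivial character of $\hat K^p$. By Shapiro's lemma we have
\[
 H^g(Y_\bL,J_n\otimes\kappa)=\Ext^g_{\bL(k)\cap K_p}(I,J_n),
\]
and the operators in question are induced by homomorphisms between the modules $I$. A vector $\varphi\in\cS^{\hat K^p}$ is a homomorphism $I\to\cS$. We define $\theta(\varphi)$ by pulling back the $\theta_n$ along it and passing to the limit.
\end{proof}

\subsection{Two Lagrangian subvarieties}

Let $A^{(1)}=E^g\times0$ and $A^{(2)}=0\times E^g$. Let $\cU_i$ be the intersection of all the Zariski neighbourhoods of the special fibre of $A^{(i)}$, either in $A_n$ or in $A$. In $A$ it is the product of $A^{(i)}$ with the local scheme of the other factor at its closed origin. We write $\tilde\cU_i$ for the inverse limit of the $\cU_i$ in the tower.

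\begin{lemma}\label{lagr}\mbox{}
\begin{itemize}
\item[(a)] The group $H^s(\tilde\cU_i,\cL_n)$ is zero for $s\ne g$, and free of rank one for $s=g$. The map from $\cS$ to the latter group is $\ev_i$ times a generator. The same holds over $W$ at the CM point.
\item[(b)] At the CM point, $\delta$ has an $\SL_g(\cO)$-invariant basis for which \eqref{intoH} is $\varphi\mapsto\sum_x\varphi(x)\tau(x)\epsilon$. Here $\epsilon$ is the Gysin class of the section $1$ of $\cP$ on $A^{(2)}$, and the sum is taken at any sufficiently high layer of the tower.
\end{itemize}
\end{lemma}

\begin{proof}
We first work over $W$ or $\Fb$. The direct image of $\cP$ on the first factor is an invertible sheaf on the origin, placed in degree $g$ \cite[\S13]{AV}. Its dual is identified with $H^g(A^{(2)},\cO)$ by restriction, so by Serre duality it is generated by $\epsilon$. (To define $\epsilon$ we fix an invariant volume form on $A^{(1)}$, and pull it back to each layer.)

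Now $[N]^*\cP=(N^2\times1)^*\cP$. By flat base change, the cohomology at the $N$-th layer is a sum of lines indexed by the $N^2$-torsion points of $A^{(1)}$, and restriction to $\cU_2$ is projection to the line at $0$. The group $\tau(\T_2)$ acts on the section $1$ by a character invariant under $-1$. As $\T_2$ is $2$-divisible, this character is trivial, so $\tau(\T_2)$ fixes $\epsilon$. The formula in (b) therefore defines a Heisenberg isomorphism, and it clearly commutes with $\SL_g(\cO)$. This proves (b), and (a) over $W$ and $\Fb$ for $i=2$. The case $i=1$ is symmetric.

Over $R_n$ the vanishing and freeness follow by flatness. The group $\tau(\T_i)$ acts on the resulting line by roots of unity of order prime to $p$ which are $1$ modulo $\mathfrak m$, and so it acts trivially. Hence the map from $\cS$ factors through $\ev_i$.
\end{proof}

The id\`ele $\eta$ satisfies the following reciprocity law.

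\begin{proposition}\label{recip}
The character $\xi_0(x)=(\eta,x)|x|^{-1/2}$ of $\A^{p\times}$ extends to a continuous $p$-adic id\`ele class character of $k$, whose square is $\chi_\cyc$.
\end{proposition}

\begin{proof}
Take $g=n=1$, let $t\in1+\gp\cO$, and consider $[t]\in\scG$. Its image in each congruence quotient has $p$-power order, so it acts trivially on $\delta_1$ by Lemma \ref{congruence}. It acts on $\epsilon$ by $t^{\pm1}\equiv1$. Hence by Lemma \ref{lagr} it preserves $\ev_2$ modulo the maximal ideal of $W$.

The character $\chi_\psi$ is trivial on rational points, at the complex place, and on pro-$p$ subgroups. So \eqref{torus} gives $\xi_0(t)\equiv1$. Since $\xi_0(t)^2=N_{k/\Q}(t)$, it follows that $\xi_0$ is $p$-adically continuous on $\cO^\times$. The result follows, because the finite id\`ele class group is $\cO^\times\backslash(\A^{p\times}\times\cO_\gp^\times)$.
\end{proof}

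Every square root $\xi$ of the cyclotomic character of $F$ is thus of the form $(d,\cdot)\,\xi_0\circ N_{F/k}$ for some $d\in F^\times$. With this choice of $d$, the relation \eqref{eichler} becomes
\begin{equation}\label{eichler2}
 \tilde T_\gq\varphi=\xi(\gq)\,T_\gq\varphi .
\end{equation}

\subsection{A modular symbol}\label{symbol}

Let $\Pi\subset\scG$ be an arithmetic group and let $\varphi\in\cS$. Suppose that we are given an arithmetic group $\Pi_0\subset\Pi\cap\SL_g(\cO)$ fixing $\varphi$, and subgroups $B_i\subset\Pi\cap\bN_i$ normalised by $\Pi_0$, such that
\begin{equation}\label{average}
 \text{the average of $\varphi$ over $B_i$ is zero for $i=1,2$.}
\end{equation}
Let $M$ be the span of $\Pi\varphi$, and $M_i$ that of $B_i\varphi$. Then $M_i$ is a sum of non-trivial characters of $B_i$ of order prime to $p$.

Let $\cB$ be an inverse limit of $W$-modules of finite length, or a Banach space or its unit ball, with a continuous action of the $p$-adic closure of $\Pi$. Each $b\in B_i$ generates a pro-$p$ group, so $b-\zeta$ is invertible on $\cB$ for any root of unity $\zeta\ne1$ of order prime to $p$. As $B_i$ is abelian, it follows that $\Hom(M_i,\cB)$ has no $B_i$-cohomology, and hence no $\Pi_0B_i$-cohomology.

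Given a cocycle $c$ of $\Pi$ with values in $\Hom(M,\cB)$, its restriction to $(\Pi_0B_i,M_i)$ is therefore $dc_i$, where $c_i$ is unique up to a coboundary. The cocycle $c_1(\varphi)-c_2(\varphi)$ defines a map
\[
 \partial:H^s(\Pi,\Hom(M,\cB))\longrightarrow H^{s-1}(\Pi_0,\cB),
\]
which is functorial in $\cB$.

We shall describe $\partial\theta_M$ at the CM point. Since we shall eventually invert $p$, we may shrink $\Pi_0$ and work at a finite layer of the tower. By \eqref{average} we have $\ev_1(\varphi)=\ev_2(\varphi)=0$. The sum in Lemma \ref{lagr}(b) is a class with support in $\Sigma=\operatorname{supp}(\varphi)\times E^g$, and $\Sigma$ does not meet $\cU_2$. By Lemma \ref{lagr}(a) and the localisation sequence, this class is the residue of a unique equivariant class
\[
 \EK(\varphi)\in H^{g-1}_{\Pi_0}(\cU_1\setminus\Sigma,\cP).
\]

\begin{proposition}\label{EK}
Up to sign, the image of $\partial\theta_M$ in $H^{g-1}(\Pi_0,J\otimes_RW)$ is the completion of $\EK(\varphi)$ at the origin.
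\end{proposition}

\begin{proof}
Let $C$ and $C_i$ be the Godement complexes of $\cL_n$ on $\tilde A_n$ and $\tilde\cU_i$. The restriction of \eqref{intoH} to $M$ is represented by a hypercocycle $c$ of $\Pi$, of degree $g$, with values in $\Hom(M,C)$. Its stalk at the origin gives $\theta_M$.

The group $\Pi_0B_i$ preserves $\tilde\cU_i$, and $\ev_i$ vanishes on $M_i$. By Lemma \ref{lagr}(a), the image of $c$ in $\Hom(M_i,C_i)$ is a $\Pi_0B_i$-coboundary $dc_i$. We may use the stalks of these $c_i$ to calculate $\partial$. Now $c_i(\varphi)$ is a $\Pi_0$-equivariant primitive of $c(\varphi)$ on $\tilde\cU_i$. Since $H^{g-1}(\Pi_0,C_i)=0$, any such primitive gives the same answer.

This last description involves only $\Pi_0$, so we may calculate it at the CM point, with cochains defined over $W$. There we take $c(\varphi)$ to be supported on $\Sigma$, and $c_2(\varphi)=0$. Then $c_1(\varphi)$ is a cocycle on $\cU_1\setminus\Sigma$ with residue $c(\varphi)$, so it represents $\EK(\varphi)$.
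\end{proof}

\section{Calculation at the CM point}

In this section we shall calculate the high derivatives of $\EK(\varphi)$. We write $V=k^g$ and $\Lambda=\cO_k^g$, and keep the notation of section \ref{symbol}.

\subsection{Jets at torsion points}

Let $V'$ be the space of antilinear forms on $V_\C=V\otimes_k\C$, and let $\Lambda'$ be the lattice of those whose imaginary parts map $\Lambda$ to $\pi\Z$. Then $A(\C)=V_\C/\Lambda\times V'/\Lambda'$. Define
\[
 (\tau_xf)(z,w)=e^{w(x)}f(z-x,w),\qquad
 (\tau'_\mu f)(z,w)=e^{\overline{\mu(z)}}f(z,w-\mu).
\]
The sections of $\cP$ at the $N$-th layer are the functions fixed by $\tau_{N\Lambda}$ and $\tau'_{N\Lambda'}$, and for $p$-integral rational $x$ the operator $\tau_x$ is $\tau(x)$. For rational $x$ and $\mu$, we also let $\tau_x$ and $\tau'_\mu$ act on finite ad\`elic Schwartz functions $\Phi$, by translation and by multiplication by $e^{\overline{\mu(v)}-\mu(v)}$ respectively. Then the assignment
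\begin{equation}\label{residue}
 \Phi\longmapsto\sum_{v\in V}\Phi(v)\,e^{w(v)}\,[z=v]
\end{equation}
is equivariant. Up to a fixed non-zero constant, it takes $\varphi\otimes1_p$ to the residue of $\EK(\varphi)$.

Represent a $p$-power torsion point $P$ by a pair $(x,\mu)\in N\Lambda[1/p]\times N\Lambda'[1/p]$, and put $\tau_P=\tau_x\tau'_\mu$. The functions $\tau_P1_p$ form a basis of the Schwartz space of $V\otimes\Q_p$. As $E_0$ is supersingular, $P$ lies in the formal group. Hence each $f\in J$, specialised to the CM point, has a jet at $-P$, which depends continuously on $f$. We define
\[
 f[\tau_P1_p]=\text{the Taylor series of $\tau_Pf$ at the origin}\ \in\C[[z,w]],
\]
and extend by linearity to define $f[\Phi_p]$ for all $\Phi_p$. A change of representative multiplies $\tau_P1_p$ and $\tau_Pf$ by the same root of unity. The pairing $(f,\Phi_p)\mapsto f[\Phi_p]$ is therefore canonical, and in particular $\SL_g(\cO)$-equivariant.

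\subsection{An explicit cocycle}

Let $\scX$ be the space of positive Hermitian forms $\mathbf h$ on $V_\C$, modulo scaling. For $u\ne0$ let $y_u=\mathbf h(\cdot,u)\in V_\C^*$. For a homogeneous polynomial $P$ on $V^*_\C$ we put
\[
 \beta_P(u)=\int_{\R_+}e^{-y_u(u)}P(y_u)\,d^gy_u ,
\]
where $d^gy$ is the holomorphic volume form and we integrate along the rays $\R_+\mathbf h$. This is a $(g-1)$-form on $\scX\times(V_\C\setminus0)$ involving only $d\mathbf h$ and $d\bar u$. It is the pullback of a holomorphic top form on an open subset of $\mathbb P(V_\C^*)$, depending holomorphically on $u$, so it is closed for $d_\scX+\bar\partial$.

For fixed $\mathbf h$, the form $\beta_1$ is a non-zero multiple of the Bochner--Martinelli kernel, whose residue is $[u=0]$ (see \cite[Chapter 5]{GH}). As $y_u$ is antiholomorphic in $u$, we have $P(\partial_z)\beta_1(v-z)=\beta_P(v-z)$. The coefficients of $\beta_P$ are $O(|u|^{-g-\deg P})$ for large $u$, locally uniformly on $\scX$.

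\begin{proposition}\label{formula}
Let $\Delta$ be a non-constant homogeneous polynomial on $V_\C^*$, regarded as a differential operator in $z$. Suppose that $\Pi_0$ fixes $\Delta$ and $\Phi=\varphi\otimes\Phi_p$, and fix $n\ge1$. For all large $m$, the image of $\partial\theta_M$ in $H^{g-1}(\Pi_0,\C[[z,w]]/(w)^n)$ under $f\mapsto\Delta^mf[\Phi_p]$ is represented by the holomorphic Taylor expansion at $z=0$ of
\[
 \mathrm{Eis}_m=c\sum_{v\in V}\Phi(v)\,e^{w(v)}\,\beta_{\Delta^m}(v-z).
\]
Here $c\ne0$ is independent of $\Phi$ and $m$.
\end{proposition}

\begin{proof}
We may shrink $\Pi_0$ and assume that $\Phi_p=\tau_P1_p$. Restrict $\EK(\varphi)$ to the product of the first factor with an infinitesimal neighbourhood of the second coordinate of $-P$, and apply $\tau_P$. We obtain an equivariant class $\mathcal E$ on the complement of $\operatorname{supp}\Phi$ in a complex torus $T=V_\C/N'\Lambda$. It takes values in the sheaf $\cF$ of $\tau_{N'\Lambda}$-invariant holomorphic functions modulo $(w)^n$, and its residue is \eqref{residue}, up to the fixed constant. By Proposition \ref{EK}, it is enough to show that $\mathrm{Eis}_m$ represents $\Delta^m\mathcal E$.

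Equivariant cohomology is calculated by invariant forms on the product with $\scX$, with differential $d_\scX+\bar\partial$. For some $m_0$ the series $\mathrm{Eis}_{m_0}$ converges locally uniformly with its derivatives, and for a suitable $c$ it has the same residue as $\Delta^{m_0}\mathcal E$. The difference therefore comes from $H^{g-1}_{\Pi_0}(T,\cF)$. The powers of $(w)$ filter $\cF$ with graded pieces which are sums of copies of $\cO_T$, and invariant vector fields act as zero on $H^\bullet(T,\cO_T)$. Hence $\Delta$ is nilpotent on $H^{g-1}_{\Pi_0}(T,\cF)$, and a further power of $\Delta$ removes the difference.
\end{proof}

\begin{lemma}\label{dirichlet}
Let $B$ be a non-zero function on the non-zero elements of a fractional ideal of $k$. If $\sum B(x)x^{-m}$ converges absolutely for $m\ge m_0$, then it is non-zero for infinitely many $m$.
\end{lemma}

\begin{proof}
These sums are the Taylor coefficients of $\sum B(x)x^{-m_0}(1-z/x)^{-1}$. This meromorphic function has a pole, so it is not a polynomial.
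\end{proof}

\subsection{Non-vanishing of the theta class}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\rho(f)$ be the value at the origin of $(\partial_{z_1}\cdots\partial_{z_g})^mf[1_p]$. The map taking $f$ to the function $y\mapsto\rho(y^{-1}f)$ is an equivariant map $J\to\cC(\bar\scG)$. By Proposition \ref{hecke} it gives a map from $\omega_\eta$ to completed cohomology. We shall show that this is non-zero for some $m$.

First let $g=1$. Choose distinct primes $\gq_1,\gq_2$ and elements $n_i\in\bN_i(k_{\gq_i})$ such that some $\varphi=(n_1-1)(n_2-1)\varphi_0$ is non-zero. There is a compact open subgroup of $\SL_2(\A^p)$ containing both $n_i$; let $\Pi$ be its intersection with $\scG$. Then \eqref{average} holds for $B_i=\Pi\cap\bN_i$, and we take $\Pi_0=1$. Here $\beta_1(u)=1/u$, so for large $m$
\[
 \rho(\partial\theta_M)=c\,m!\sum_{v\in\cO}\varphi(v)\,v^{-m-1}.
\]
By Lemma \ref{dirichlet} this is non-zero for some $m$. The construction of $\partial$ expresses this number as the pairing of our class in $H^1(\Pi,\Hom(M,\cC(\bar\scG)))$ with a $1$-cycle having coefficients in the continuous dual.

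For general $g$, restrict to $\Pi^g$ and $M^{\otimes g}$, and to those deformations which are products of $g$ abelian surfaces. By the K\"unneth formula the theta class becomes the $g$-fold cross product of the one above, so it pairs non-trivially with the product cycle. Finally, restriction to a subgroup of finite index is injective on cohomology with coefficients in a $\C_p$-vector space. Hence some element of $M^{\otimes g}$ has non-zero image at all sufficiently small levels.
\end{proof}

\section{The $p$-adic Shintani lift}

We now return to the dual pair $\bH\times\bG$, so $g=3r$ and $V_\C=\bigoplus V_\sigma$. We identify each $V_\sigma$ with its dual using $\langle\ ,\ \rangle$, and take $\Delta(y)=\prod_\sigma Q(y_\sigma)$.

Replacing $(\pi,\xi)$ by $(\pi\otimes\chi,\xi\chi)$ for a quadratic character $\chi$ does not change the numbers $\xi(\gq)a_\gq$. By the sign condition we may therefore assume that $L(\frac12,\pi)\ne0$. If $\pi$ is unramified at $p$ then we may take $\chi$ trivial at $p$, so the same reduction applies to Theorem \ref{thmB}. We then choose $d$ so that \eqref{eichler2} holds, and fix an open pro-$p$ subgroup $K'_p$ of $\bG(F\otimes\Q_p)$ contained in $\bar\scG$.

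\subsection{Choice of a Schwartz function}

\begin{lemma}\label{choice}
Let $b_t(\varphi)=\sum_ib_t(\alpha_i,\varphi\otimes\Phi_{p,i})$ be a finite sum, and suppose that the functional $b_{t_0}$ is non-zero. Then there exist $\varphi\in\cS$, a congruence subgroup $\Gamma'\subset\bG(F)$ of level $K'_p$ at $p$, and a torsion-free subgroup $U\subset\cO_F^\times$ of finite index, with the following properties.
\begin{itemize}
\item[(a)] We have $[U]\subset\Gamma'$ and $N_{F/k}(U)=1$, and $U$ fixes $\varphi$ and the $\Phi_{p,i}$.
\item[(b)] Condition \eqref{average} holds for $B_i=\Gamma'\cap\bN_i$, and $Q$ takes no square value on the support of $\varphi$.
\item[(c)] The sum of $b_t(\varphi)$ over those $t\in F^\times/U^2$ with $N_{F/k}(t)=N_{F/k}(t_0)$ is non-zero.
\end{itemize}
\end{lemma}

\begin{proof}
We now write $\bN_i$ for the corresponding subgroups of $\bG$. Let $\gq_1\nmid p$ be a prime. The functional $b_{t_0}$ transforms under $\bN_2(F_{\gq_1})$ by a non-trivial character. It cannot also be invariant under $\bN_1(F_{\gq_1})$, since these two subgroups generate a perfect group. Hence $b_{t_0}(\varphi)\ne0$ for some $\varphi=(n_1-1)\varphi_0$ with $n_1\in\bN_1(F_{\gq_1})$.

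Next choose $\gq_2\nmid p\gq_1$ at which $t_0$ is not a square, and multiply $\varphi$ by the characteristic function of $Q(v)\in t_0\cO_{\gq_2}^{\times2}$. This does not change $b_{t_0}(\varphi)$, and it makes the average of $\varphi$ over a large compact subgroup of $\bN_2(F_{\gq_2})$ vanish. There is a tame level containing this subgroup, the element $n_1$ and the integral diagonal matrices. This defines $\Gamma'$, and (b) follows from strong approximation for $\bN_i$. We choose $U$ small enough to satisfy (a).

The $t$ with $b_t(\varphi)\ne0$ lie in a fractional ideal, so those in (c) form finitely many $U^2$-orbits. By Chevalley's theorem \cite{Ch}, every subgroup of finite index in a finitely generated subgroup of $F^\times$ is a congruence subgroup, with modulus prime to any given ideal. Hence these orbits have disjoint images modulo some ideal $\mathfrak n$ prime to $p\gq_1\gq_2$. Multiply $\varphi$ by the characteristic function of $Q(v)\in t_0U^2\bmod\mathfrak n$. This preserves (a) and (b), and leaves only the term $t_0$ in (c).
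\end{proof}

\subsection{Unfolding}

Let $\varphi$, $\Gamma'$ and $U$ satisfy (a) and (b), let $\Phi=\varphi\otimes\Phi_p$, and choose the level $K$ of $Y$ to fix $\alpha$ and $\Phi$. For $e_\sigma\in V_\sigma$, let $\partial_{e_\sigma}$ be the derivative in $z$ in the direction $e_\sigma$, and $\partial'_{e_\sigma}$ the derivative in $w$ in the direction $\overline{\langle\cdot,e_\sigma\rangle}$. Define $\rho_m=\rho_m^{\Phi_p}:J\to\cV$ by
\[
 \rho_m(f)(e)=\Big(\Delta^m\prod_\sigma(\partial_{e_\sigma}\partial'_{e_\sigma})^\ell f[\Phi_p]\Big)(0,0).
\]
This map is continuous, $K_p$-equivariant and $U$-invariant.

On the component $\Gamma_h\backslash X$ we apply section \ref{symbol} to $h\varphi$, with $\Pi=\Gamma_h\times\Gamma'$ and $\Pi_0=\Gamma_h\times[U]$. We then apply $\rho_m$, and pair with the fundamental class of $U\cong\Z^{r-1}$. This gives a class in $H^{2r}(Y,\cV)$. Let $I_m(\alpha,\Phi)$ be its pairing with $\alpha$, multiplied by $\vol(K)$.

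\begin{proposition}\label{unfold}
For all large $m$ there is a constant $c_m\ne0$, independent of $\alpha$ and $\Phi$, such that
\[
 I_m(\alpha,\Phi)=c_m\sum_{t\in F^\times/U^2}b_t(\alpha,\Phi)\,N_{F/k}(t)^{-m-\ell-1}.
\]
The series converges absolutely.
\end{proposition}

\begin{proof}
We use Proposition \ref{formula}, restricted to the submanifold $X\times\R_+^r/\R_+$ of $\scX$ on which the $V_\sigma$ are orthogonal and $y_{v,\sigma}$ is a positive multiple of $H_\sigma v_\sigma^*H_\sigma^{-1}$. Here $H_\sigma$ is a positive Hermitian matrix, representing a point of hyperbolic $3$-space. Unfolding the integral over $\R_+^r/U$, we find that the class in $H^{2r}(\Gamma_h\backslash X,\cV)$ is a non-zero constant multiple of
\[
 \sum_{v\in V/U}\Phi(h^{-1}v)\bigwedge_\sigma\Omega(v_\sigma),\qquad
 \Omega(v)=\overline{\langle v,e\rangle}^{\,\ell}\int_{\R_+}e^{-\langle y_v,v\rangle}Q(y_v)^m\langle y_v,e\rangle^\ell\,d^3y_v .
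\]

Let $\|v\|$ be the length of $v$ at the point $H$. Since $Q(Hv^*H^{-1})=\overline{Q(v)}$, we have $|\Omega(v)|\ll|Q(v)|^m\|v\|^{-4m-3}$ in the invariant metrics. Moreover $\|v\|^2=|Q(v)|\cosh2\varrho$, where $\varrho$ is the distance from $H$ to the geodesic of $v$. For large $m$ the sum of absolute values is therefore bounded by a convergent Epstein zeta function, and has moderate growth. We may thus integrate against $\alpha$ and unfold over $\Gamma_h$.

The term indexed by $v$ is an integral over the normal bundle of $C_v$. On this bundle, $\alpha$ differs from the pullback of $\alpha|_{C_v}$ by the derivative of a form whose growth in $\varrho$ is at most exponential, at a rate independent of $m$. The closed form $\Omega(v)$ is $O(e^{-4m\varrho})$. By Stokes's theorem we may replace $\alpha$ by this pullback. It remains to integrate $\Omega(v)$ over a disc normal to the geodesic.

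We may assume that $v=c\,v_0$ with $v_0=\smat100{-1}$. The disc consists of the points $H=\smat1x{\bar x}1$ with $|x|<1$. Putting $\zeta=2x/(1+|x|^2)$, we find that
\[
 y_v=s\,c^{-1}y_\zeta,\qquad y_\zeta=\begin{pmatrix}1&-\zeta\\ \bar\zeta&-1\end{pmatrix},\qquad s=\langle y_v,v\rangle>0,\quad|\zeta|<1 .
\]
Then $Q(y_\zeta)=1-|\zeta|^2$, and $d^3y_v$ is a fixed multiple of $c^{-3}s^2\,ds\,d\zeta\,d\bar\zeta$. So the integral is a non-zero constant times
\[
 c^{-2m-\ell-3}\;\overline{\langle v,e\rangle}^{\,\ell}\int_{|\zeta|<1}(1-|\zeta|^2)^m\langle y_\zeta,e\rangle^\ell\,d\zeta\,d\bar\zeta .
\]
The last integral is a polynomial of degree $\ell$ on the isotropic cone, invariant under the compact diagonal torus. It is therefore a multiple of $\langle v_0,e\rangle^\ell$. This multiple is non-zero for large $m$, because the measure, once normalised, concentrates at $\zeta=0$. Hence the integral over the disc is a non-zero constant times $c^{-1}Q(v)^{-m-\ell-1}|\langle v,e\rangle|^{2\ell}$. Taking the product over $\sigma$ and summing over $v$ gives the formula.
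\end{proof}

\subsection{Construction of the eigenclass}

\begin{proof}[Proof of Theorem \ref{thmA}]
The existence of $\xi$ follows from Proposition \ref{recip}. Choose $\alpha$ and $\Phi_p$ by Lemma \ref{periods}, and then $\varphi$, $\Gamma'$ and $U$ by Lemma \ref{choice}. By Proposition \ref{unfold} and Lemma \ref{dirichlet}, we may fix $m$ with $I_m(\alpha,\Phi)\ne0$.

Let $\bar U$ be the closure of $[U]$ in $K'_p$, and put $\cB=\cC(K'_p/\bar U)$. The map taking $f$ to $y\mapsto\rho_m(y^{-1}f)$ is a $K_p\times K'_p$-equivariant map $J\to\cV\otimes\cB$. We apply it to the theta class, take the cup product with $\alpha$, and integrate over $Y$. Writing $M$ for the span of $\Gamma'\varphi$, we obtain a class
\[
 \Theta\in H^r(\Gamma',\Hom(M,\cB)).
\]
These operations commute with $\partial$ up to sign. Thus evaluating $\partial\Theta$ at $1\in K_p'$, and on the fundamental class of $U$, gives $\pm I_m(\alpha,\Phi)/\vol(K)$. In particular $\Theta\ne0$.

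Shrink the tame level to obtain $\Gamma\subset\Gamma'$ acting on $M$ by $\kappa$. The restriction of $\Theta$ to $\Gamma$ is a collection of classes $\Theta(\varphi')\in H^r(\Gamma,\cB\otimes\kappa)$, indexed by a basis of $M$. By Proposition \ref{hecke}, equation \eqref{eichler2} and the self-adjointness of $T_\gq$, we have for almost all $\gq$
\[
 \tilde T_\gq\Theta(\varphi')=\xi(\gq)\,\Theta(T_\gq\varphi')=\xi(\gq)a_\gq\,\Theta(\varphi').
\]
Composing corestriction to $\Gamma'$ with the functional of the previous paragraph, we obtain for some $\varphi'$ a functional $l$ with $l(\Theta(\varphi'))\ne0$. If $F=k$ then $U$ is trivial, and $\Theta(\varphi')$ is the required eigenvector in $\tH^1_\varepsilon$.

In general let $\cB^\circ$ be the unit ball of $\cB$. By construction, $l$ is integral on $H^r(\Gamma,\cB^\circ\otimes\kappa)$. Let $x$ be an element of this group mapping to a non-zero multiple of $\Theta(\varphi')$. The module $\cB^\circ/p^n$ is a union of modules of functions on finite quotients $K'_p/K''_p$. By Shapiro's lemma, $x\bmod p^n$ therefore comes from the cohomology modulo $p^n$ at some finite level $K''_p$. If a Hecke operator $\tilde T$ annihilates that cohomology, then $\tilde Tx$ is divisible by $p^n$, so its eigenvalue $\lambda$ satisfies $|\lambda\,l(x)|\le|p|^n$. This proves continuity.
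\end{proof}

\section{Interpolation in families}

In this section $F=k$ and $K_p=\bH(\cO_\gp)$. We write $q=N\gp$.

\subsection{Overconvergent eigenclasses}

Let $Z$ be a reduced irreducible affinoid over $\C_p$, and let $\nu:\cO_\gp^\times\to\cO(Z)^\times$ be a continuous character. Let $\scC$ be the set of primitive isotropic vectors in $V(\cO_\gp)$; this is the $K_p$-orbit of $e_0=\smat0100$. We write $\cA_\nu$ for the module of locally $\Q_p$-analytic functions $\scC\to\cO(Z)$ which are homogeneous of weight $\nu$, and $\cD_\nu$ for its continuous $\cO(Z)$-dual. At a point where $\nu(t)=(t\bar t)^\ell$, restriction to polynomials gives a map $\cD_\nu\to\cV^*$.

\begin{definition}\label{family}
A \emph{family through $\pi$} is a class $\boldsymbol\alpha\in H^1_c(Y,\cD_\nu)$, with $T_\gq\boldsymbol\alpha=\mathbf a_\gq\boldsymbol\alpha$ for almost all $\gq$, together with a point $z_0\in Z$ of weight $(t\bar t)^\ell$ at which the image $\alpha$ of $\boldsymbol\alpha$ in $H^1_c(Y,\cV^*)$ is a non-zero element of $\pi_f$.
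\end{definition}

\begin{remark}\label{components}
Such families arise as follows (compare \cite[\S\S3--4]{BW}). Near a small slope refinement of $\pi$ the eigenvariety is a curve, and by the control theorem the overconvergent cohomology is calculated by an injective map of free modules of equal rank over weight space, placed in degrees $1$ and $2$. A Hecke operator has the same characteristic polynomial on the two modules. Hence after base change to any field, the kernel and cokernel contain the same systems of eigenvalues.

On the normalisation of any component we therefore obtain, locally, an eigenclass in degree $1$, which we may scale to be non-zero at $z_0$. Its trace from Iwahori level to level $K_p$ is a family through $\pi$. Indeed, the trace of a $\gp$-stabilised vector is $q-\lambda'/\lambda$ times the spherical vector, where $\lambda,\lambda'$ are the Satake parameters, and this is non-zero as $\pi_\gp$ is generic.
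\end{remark}

\subsection{Restriction to an isotropic surface}

We use the basis $e_0,v_0,{}^te_0$ of $V$. Let $E\times E\subset A$ be the product of the first factor of $A^{(1)}$ and the third factor of $A^{(2)}$. Its tangent directions are $\partial_{e_0}$ and $\partial'_{e_0}$, and $\cP$ is canonically trivial on it. In the coordinates $(z,w)$ the trivialising section is $1$, and it is fixed by $\tau_P$ for $P\in E\times E$. Let $\gD$ be the rigid generic fibre of the formal group of $E$, which is an open disc.

\begin{lemma}\label{rigid}
For each $m$ and each $f\in J$ there is a rigid function $G_f$ on $\gD^2$ whose Taylor series at each torsion point $-P$ is the restriction of $\Delta^mf[\tau_P1_p]$ to the plane above. On a closed bidisc, $G_f$ depends linearly and boundedly on the restriction of $f$ to a closed polydisc in $\gD^6$. If $b\in\bH(\cO)$ satisfies $be_0=te_0$, then
\[
 G_{b^{-1}f}(P_1,P_2)=G_f(tP_1,\bar tP_2).
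\]
\end{lemma}

\begin{proof}
Let $E^\natural\to E$ be the universal vector extension over $\C_p$, which classifies line bundles with connection \cite{MM}. The ring $\cO_k$ acts on the tangent spaces of the kernel and of $E$ by different embeddings, so the tangent map has a unique equivariant splitting. This integrates to a homomorphic section $s$ on a small disc. Multiplication by $p$ is invertible on the kernel, so $s$ extends uniquely to $\gD$ by the rule $p^ns(x)=s(p^nx)$. It takes torsion points to torsion points. Thus $\cP$ acquires an integrable connection $\nabla$ along $A^{(1)}$ over $\gD^6$.

In the complex uniformisation, the connection $\partial_z$ also defines an equivariant homomorphic section near $w=0$. It therefore has the same formal expansion as $\nabla$. Conjugating it by $\tau_x$ leaves it unchanged, and conjugating it by $\tau'_\mu$ tensors it with a connection of finite monodromy. Hence $\tau_P\nabla f=\partial_z\tau_Pf$ at the origin for every torsion point $P$.

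We define $G_f$ to be the restriction of $\Delta(\nabla)^mf$ to $\gD^2$. The first two assertions follow. The last holds for the Taylor series at the origin, and hence everywhere.
\end{proof}

\subsection{Fourier theory}

The formal group of $E$ is a Lubin--Tate group for $k_\gp$. We recall the results of \cite[\S\S2--3]{ST}. The points $P\in\gD$ parametrise the locally $k_\gp$-analytic characters $\chi_P$ of $\cO_\gp$, with $\chi_{tP}(x)=\chi_P(tx)$, and torsion points give the characters of finite order. The transform $\mu\mapsto(P\mapsto\int\chi_P\,d\mu)$ is a topological isomorphism from locally $k_\gp$-analytic distributions to $\cO(\gD)$. Under it, the invariant derivation corresponds to multiplication by a non-zero multiple of $x$. Applying this in each variable, we attach to $G_f$ a distribution $\mu_f$ on $\cO_\gp^2$.

For $n$ large and $u\in1+\gp^n$ we have $\nu(u)=u^{s_1}\bar u^{s_2}$, with $s_i\in\cO(Z)$ and $s_i(z_0)=\ell$. Choose representatives $c$ for $\cO_\gp^\times/(1+\gp^n)$, and put $\nu_2(cu)=c^\ell u^{s_2}$. Define
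\[
 \Psi(x_1,x_2)=\nu(x_1)\,\nu_2(x_2/\bar x_1)
\]
when both $x_i$ are units, and $\Psi=0$ otherwise. Multiplying the $x_i$ by elements $u_i\in1+\gp^n$ multiplies $\Psi$ by $u_1^{s_1}u_2^{s_2}$, so $\Psi$ is locally $k_\gp$-analytic. Also $\Psi(tx_1,\bar tx_2)=\nu(t)\Psi(x_1,x_2)$.

For $e\in\scC$ let $\Phi_e$ be the Schwartz function
\[
 \Phi_e(v)=1_{\cO_\gp^\times}(\langle v,e\rangle)\Big(1_p(v)-q^{-1}\sum_{u\in\gp^{-1}/\cO_\gp}1_p(v-ue)\Big).
\]
If $e'\equiv e\bmod\gp$ then $2\langle e,e'\rangle=-Q(e-e')\in\gp^2$. Hence $\Phi_e$ depends only on the line spanned by $e$ modulo $\gp$.

\begin{proposition}\label{flat}
The formula $f^\flat(he_0)=\int\Psi\,d\mu_{h^{-1}f}$ defines a continuous $K_p$-equivariant map from $J$ to the Banach module of functions in $\cA_\nu$ with some fixed radius of analyticity. At $z_0$ we have $f^\flat(e)=c\,\rho_m^{\Phi_e}(f)(e)$ for a constant $c\ne0$.
\end{proposition}

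\begin{proof}
By Lemma \ref{rigid} and density, replacing $f$ by $b^{-1}f$ multiplies $\int\Psi\,d\mu_f$ by $\nu(t)$ whenever $b\in K_p$ and $be_0=te_0$. So $f^\flat$ is well defined and homogeneous, and equivariance is clear.

The functional $f\mapsto\int\Psi\,d\mu_f$ factors continuously through the Banach space of sections of $\cP$ on a closed polydisc in $\gD^6$. An element $h\in K_p$ acts on this space by substitution of integral power series and multiplication by a unit. As $h\to1$, these series tend to the coordinates and to $1$ in the adic topology, so $h\to1$ in operator norm. On a small uniform subgroup with basis $h_i$, the action of $\prod h_i^{x_i}$ is then $\prod\exp(x_i\log h_i)$, which is analytic. This gives the fixed radius.

At $z_0$ we have $\Psi=x_1^\ell x_2^\ell\,1_{\cO_\gp^\times}(x_1)1_{\cO_\gp^\times}(x_2)$, and $1_{\cO_\gp^\times}=1-q^{-1}\sum_{P\in E[\gp]}\chi_P$. As $P$ runs through $E[\gp]^2$, the functions $\tau_P1_p$ are the products of the translates $1_p(v-ue_0)$, for $u\in\gp^{-1}/\cO_\gp$, with the additive characters of $\langle v,e_0\rangle\bmod\gp$. Lemma \ref{rigid} now gives the stated formula at $e_0$. The general case follows by equivariance and continuity.
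\end{proof}

\subsection{The lift of a family}

\begin{proof}[Proof of Theorem \ref{thmB}]
For each isotropic line $i$ modulo $\gp$, let $\Phi_i$ be the corresponding function $\Phi_e$. Specialise $\boldsymbol\alpha$ at $z_0$ and restrict it to polynomials on the part of $\scC$ above $i$. This gives a class $\alpha_i$ of principal level $\gp$. It has the same eigenvalues as $\pi$, so it lies in $\pi_f$, and $\sum\alpha_i=\alpha$.

Choose $t_0$ as in the second part of Lemma \ref{periods}. We claim that
\[
 \Phi_e=(1-q^{-1})1_p\quad\text{on the quadric }Q=t_0 .
\]
If $v$ is integral and $Q(v)=t_0$, then $v^\perp$ is anisotropic modulo $\gp$, so $\langle v,e\rangle$ is a unit and the claim holds. If $v$ is not integral and $\Phi_e(v)\ne0$, then $v=v'+ue$ with $v'$ integral, $u$ not integral and $\langle v',e\rangle$ a unit. In that case $Q(v)=Q(v')+2u\langle v',e\rangle$ is not integral. This proves the claim, and so
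\[
 \sum_ib_{t_0}(\alpha_i,\varphi\otimes\Phi_i)=(1-q^{-1})\,b_{t_0}(\alpha,\varphi\otimes1_p)
\]
is a non-zero functional of $\varphi$. By Lemma \ref{choice}, Proposition \ref{unfold} and Lemma \ref{dirichlet}, we may choose $\varphi$, $\Gamma'$ and $m$ such that $\sum_iI_m(\alpha_i,\varphi\otimes\Phi_i)\ne0$.

We now repeat the proof of Theorem \ref{thmA} with $\cB=\cC(K'_p,\cO(Z))$, replacing $\rho_m$ by $f\mapsto f^\flat$ and $\alpha$ by $\boldsymbol\alpha$. This gives a class $\boldsymbol\Theta\in H^1(\Gamma',\Hom(M,\cB))$. Its components at level $\Gamma$ are eigenvectors for $\tilde T_\gq$, with eigenvalues $\xi(\gq)\mathbf a_\gq$. Put
\[
 L=(\partial\boldsymbol\Theta)(1)\in\cO(Z).
\]
By Proposition \ref{flat}, $L(z_0)$ is a non-zero multiple of $\sum_iI_m(\alpha_i,\varphi\otimes\Phi_i)$, so $L(z_0)\ne0$. At any point $z$ with $L(z)\ne0$, the specialisation of $\boldsymbol\Theta$ is non-zero. One of its components is then the required eigenvector in $\tH^1_\varepsilon$.

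Finally, the last paragraph of the proof of Theorem \ref{thmA} shows that $\tilde T\mapsto\boldsymbol\lambda(\tilde T)\,l(x)$ is continuous, where $\boldsymbol\lambda(\tilde T)\in\cO(Z)$ is the eigenvalue and $l(x)$ is a non-zero element of $\cO(Z)$. Multiplication by $l(x)$ is a closed embedding of the affinoid domain $\cO(Z)$ in itself. Hence $\boldsymbol\lambda$ is continuous.
\end{proof}

\end{document}
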